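\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gh}{gh}
\DeclareMathOperator{\Mo}{Mo}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{On the stable rationality of Fermat hypersurfaces}
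\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N\ge5$, and let $p^n$ be the exact power of a prime $p$ dividing $N$. We prove that the
complex Fermat hypersurface of degree $N$ in $\PP^r$ has no decomposition of the diagonal, and so is
not stably rational, whenever $2\le r<N+N/p+\cdots+N/p^n$. This includes the Fermat hypersurface of
Fano index one in every degree $N\ge5$, and all dimensions up to $2N-3$ when $N$ is a power of $2$.
The same conclusion holds for the Fermat quartic fivefold. We use Witt vectors to reduce the
hypersurface modulo $p$ to a tower of $n$ inseparable covers, and Moore determinants to control a
differential form near the singularities of this tower.
\end{abstract}

\section{Introduction}\label{Sintro}

A variety $X$ is \emph{stably rational} if $X\times\PP^a$ is rational for some $a$. A smooth complex
hypersurface of degree $N$ in $\PP^r$ with $r<N$ carries a holomorphic form of top degree, so it is
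not stably rational. For $r\ge N$ it is a Fano variety of index $r+1-N$, and the question is much
harder. Every smooth hypersurface of index one and degree at least $4$ is irrational (\cite{IM},
\cite{dF}), but the proof says nothing about stable rationality. The known results on stable
rationality come from the specialization method of Voisin \cite{Vo} and Colliot-Th\'el\`ene and
Pirutka \cite{CTP}, which shows that a variety has no decomposition of the diagonal. Building on
work of Koll\'ar \cite{Ko}, Totaro \cite{To} applied it to very general hypersurfaces of dimension up
to about $3N/2$, and Schreieder \cite{Sch} reached dimensions exponential in $N$. Very general
hypersurfaces of degree at least $4$ have now been treated in all dimensions, by Hotchkiss \cite{Ho}
for $N\ge5$ and by B\"ohning, von Bothmer, Pirutka, and Zhang \cite{BBPZ} for $N=4$.

These results concern very general hypersurfaces, or hypersurfaces whose equations are designed to
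have a prescribed degeneration. They leave open the case of the most familiar smooth hypersurface,
the \emph{Fermat hypersurface}
\[
T_0^N+T_1^N+\cdots+T_r^N=0 .
\]
In fact, it does not always behave like a very general one. Fermat cubics of positive even dimension
are rational, and those of any dimension at least $2$ have a decomposition of the diagonal
(\cite{CT}). There are also Fermat hypersurfaces of arbitrarily large degree with a decomposition of
the diagonal, the degree being roughly half the dimension (\cite[\S8.2]{A1}). As far as we know, no
complex Fano Fermat hypersurface has been shown to be stably irrational. In this paper we show this
for infinitely many of them.

Let $p$ be a prime dividing $N$, write $N=mp^n$ with $p\nmid m$, and set
\begin{equation}\label{ED}
D=N+\frac Np+\cdots+\frac N{p^n}=m(1+p+\cdots+p^n).
\end{equation}
Suppose that
\begin{equation}\label{Erange}
N\le r<D,\qquad\text{and either } N\ge5 \text{ or } (N,r)=(4,6).
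\end{equation}
Our main theorem (Theorem \ref{Tmain}) says that, under (\ref{Erange}), the Fermat hypersurface of
degree $N$ in $\PP^r_\CC$ has no decomposition of the diagonal. Hence it is neither stably rational
nor retract rational. More precisely, its torsion order is divisible by $p$, and the same is true for
every hypersurface whose equation is congruent to the Fermat equation modulo $p^{n+1}$.

Since $D>N$, the theorem applies to index one in every degree $N\ge5$. For even $N\ge6$ it applies in
all dimensions up to $3N/2-2$, which is Totaro's range for very general hypersurfaces. For
$N=2^n\ge8$ it applies in all dimensions up to $2N-3$. So for these degrees, examples like those of
\cite{A1} cannot have dimension less than twice the degree minus two. Our argument does not decide the
Fermat quartic threefold and fourfold (Remark \ref{Rexceptions}).

The proof reduces the Fermat hypersurface modulo $p$. The sum $\sum T_i^N$ is the $n$th ghost
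component of the Witt vector $\sum[T_i^m]$. This leads to a model whose special fiber $Z$ is obtained
from the Fermat hypersurface of degree $m$ by extracting $p$th roots of $n$ polynomials, of degrees
$mp,\ldots,mp^n$. For $n=1$, this is a degeneration of the type introduced by Mori \cite{Mo} and used
in \cite{Ko} and \cite{To}, and the polynomial that occurs is familiar from the reduction of Fermat
curves of prime degree (\cite{Mc}). Koll\'ar's construction of differential forms on inseparable
covers extends to the tower, and gives a nonzero form $\eta$ on a dense open subset of $Z$ when $r<D$.

The difficulty is that we cannot choose the $n$ polynomials to be general. The singularities of $Z$
are usually not isolated, and we do not know a resolution. We follow Schreieder's idea
(\cite[Proposition 3.1]{Sch}) of showing that the obstruction vanishes over the singular locus. The
prime-to-$p$ alterations that his argument would need here are not available, so we check the
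vanishing on discrete valuations and use the reciprocity law for K\"ahler differentials from
\cite{IR}. The check is possible because the relevant Jacobian minors are Moore determinants, which
are products of linear forms.

In \S\ref{Scycles}, we explain how a form on a singular variety obstructs a decomposition of the
diagonal. We construct the model in \S\ref{Smodel} and the form $\eta$ in \S\ref{Sforms}, and we deduce
the main theorem in \S\ref{Sfinish}. The valuation estimates needed for $\eta$ are postponed to
\S\ref{Scomputations}.

\subsection{Conventions}
Throughout, $k$ is an algebraic closure of $\FF_p$. Differential forms on $k$-schemes are taken
relative to $k$. As $k$ is perfect, they agree with absolute differential forms. A variety is
integral. A valuation takes the value $\infty$ at $0$, and a statement that something lies in
$t^\infty\cL$, for a module $\cL$, means that it is zero.

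\section{Zero-cycles and differential forms}\label{Scycles}

Let $V$ be a proper variety over an algebraically closed field, and let $K$ be its function field. The
generic point of $V$ defines a $K$-rational point $\Delta_V$ of $V_K$. For $M\in\ZZ$, we say that
$M\Delta_V$ \emph{decomposes} if $M\Delta_V=z_K$ in $\CH_0(V_K)$ for some zero-cycle $z$ on $V$. The
least positive such $M$, if there is one, is the \emph{torsion order} of $V$. If $\Delta_V$ itself
decomposes, then $V$ has a \emph{decomposition of the diagonal}. This is the case when $V$ is retract
rational, and in particular when it is stably rational (\cite[Lemma 2.4]{Sch}). If $V$ is smooth and
projective over $\CC$ and there is a dominant rational map $\PP^{\dim V}\dashrightarrow V$ of degree $M$,
then $M\Delta_V$ decomposes (see \cite{CL}).

We recall the standard specialization argument (cf.\ \cite{CTP}, \cite{Sch}).

\begin{lemma}\label{Lspecialize}
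Let $R$ be a complete discrete valuation ring with residue field $k$ and fraction field $L$. Let $\cX$
be a flat proper $R$-scheme with geometrically integral generic fiber $X$ and integral special fiber
$Z$. If $M\Delta_{X_{\overline L}}$ decomposes, then so does $M\Delta_Z$.
\end{lemma}

\begin{proof}
After a finite extension of $L$, which does not change $Z$, we have $M\Delta_X=z_{L(X)}$ in
$\CH_0(X_{L(X)})$, where $z$ is a combination of $L$-points. The local ring of $\cX$ at the generic point
of $Z$ is a discrete valuation ring with fraction field $L(X)$ and residue field $k(Z)$. Base change
of $\cX$ to this ring gives a specialization map $\CH_0(X_{L(X)})\to\CH_0(Z_{k(Z)})$
(\cite[\S20.3]{Fu}). It sends $\Delta_X$ to $\Delta_Z$, and an $L$-point of $X$ to a $k$-point of $Z$.
\end{proof}

The next statement is part of the theorem that K\"ahler differentials form a reciprocity functor. Its
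second half is the condition (MC) of \cite{IR} for a section defined on the whole curve.

\begin{proposition}[\cite{IR}, \S2.6]\label{Preciprocity}
For finite extensions $K'/K$ of finitely generated fields over $k$, separable or not, there are
additive trace maps $\Tr_{K'/K}:\Omega^q_{K'}\to\Omega^q_K$. They are transitive in towers, and the
composite $\Omega^q_K\to\Omega^q_{K'}\to\Omega^q_K$ is multiplication by $[K':K]$. If $C$ is a regular
connected projective curve over $K$, if $\alpha\in H^0(C,\Omega^q_{C/k})$, and if $g$ is a nonzero rational
function on $C$, then
\[
\sum_{c\in C}\ord_c(g)\,\Tr_{\kappa(c)/K}(\alpha(c))=0 .
\]
Here $c$ runs over the closed points, and $\alpha(c)\in\Omega^q_{\kappa(c)}$ is the pullback of $\alpha$.
\end{proposition}

Let $\cO$ be a discrete valuation ring essentially of finite type over $k$, with uniformizer $t$ and
fraction field $E$. Write $\cL^q$ for the $\cO$-submodule of $\Omega^q_E$ generated by the forms
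$\frac{da_1}{a_1}\wedge\cdots\wedge\frac{da_q}{a_q}$ with $a_i\in E^\times$. The module $\Omega^q_\cO$ is free, so
it embeds in $\Omega^q_E$. Writing each $a_i$ as a unit times a power of $t$, we see that
\begin{equation}\label{Elog}
t\cL^q\subseteq t\,\Omega^q_\cO+dt\wedge\Omega^{q-1}_\cO .
\end{equation}
Thus a form in $t\cL^q$ is regular, and its pullback to the residue field is zero.

\begin{definition}\label{Dvanish}
Let $Z$ be a proper variety over $k$, and let $Z^\circ$ be a smooth dense open subset. A form
$\eta\in H^0(Z^\circ,\Omega^q)$ \emph{vanishes at the boundary} if $f^*\eta\in t\cL^q$ for every $\cO$ as above
and every $k$-morphism $f:\Spec\cO\to Z$ that sends the generic point into $Z^\circ$ and the closed point
into $Z\setminus Z^\circ$.
\end{definition}

Note that $f$ is not required to be dominant. When $Z^\circ=Z$ is smooth and projective, the following
proposition is due to Totaro (\cite[Lemma 2.2]{To}).

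\begin{proposition}\label{Pobstruction}
Suppose that $q\ge1$ and that a nonzero form $\eta\in H^0(Z^\circ,\Omega^q)$ vanishes at the boundary. If
$M\Delta_Z$ decomposes, then $p\mid M$.
\end{proposition}

\begin{proof}
Let $K=k(Z)$. A closed point $P$ of $Z_K$ gives a morphism $\iota_P:\Spec\kappa(P)\to Z$. Define
\[
\langle P\rangle=\begin{cases}\Tr_{\kappa(P)/K}(\iota_P^*\eta)&\text{if $\iota_P$ lands in $Z^\circ$,}\\
0&\text{otherwise,}\end{cases}
\]
and extend linearly to a map from zero-cycles on $Z_K$ to $\Omega^q_K$.

We claim that this map factors through $\CH_0(Z_K)$. Let $\nu:C\to Z_K$ be the normalization of an
integral curve in $Z_K$, let $f:C\to Z$ be the induced map, and let $g$ be a nonzero rational function
on $C$. We must show that $\langle\nu_*\mathrm{div}(g)\rangle=0$. This is clear if $f(C)$ does not meet
$Z^\circ$. Otherwise the generic point of $C$ maps into $Z^\circ$. By the hypothesis and (\ref{Elog}), the
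form $f^*\eta$ extends to a regular form $\alpha$ on $C$, and $\alpha(c)=0$ whenever $f(c)\notin Z^\circ$. If
$f(c)\in Z^\circ$, then $\alpha(c)$ is pulled back from $\kappa(\nu(c))$. In both cases
\[
\Tr_{\kappa(c)/K}(\alpha(c))=[\kappa(c):\kappa(\nu(c))]\,\langle\nu(c)\rangle=\langle\nu_*c\rangle ,
\]
so the claim follows from Proposition \ref{Preciprocity}.

We have $\langle\Delta_Z\rangle=\eta$, which is nonzero in $\Omega^q_K$. If $z$ is a zero-cycle on $Z$, then
$\langle z_K\rangle=0$, because $\Omega^q_k=0$. So if $M\Delta_Z$ decomposes, then $M\eta=0$, and $p\mid M$.
\end{proof}

\section{Fermat hypersurfaces}\label{Sfermat}

For the rest of the paper, fix $N=mp^n$ and $r$ satisfying (\ref{Erange}). Set
\[
q=r-n-1,\qquad e=D-r-1 .
\]
Then $e\ge0$. One checks from (\ref{Erange}) that $r\ge2n+1$, so $q\ge n\ge1$. Fix a form
\[
F=T_0^N+\cdots+T_r^N+p^{n+1}H ,
\]
where $H\in\ZZ[T_0,\ldots,T_r]$ is homogeneous of degree $N$, possibly zero. Let $X\subset\PP^r$ be the
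hypersurface $F=0$ in characteristic $0$. It is smooth, since the forms $p^{-n}\partial F/\partial T_i$ reduce
modulo $p$ to $mT_i^{N-1}$ and so have no common zero.

Put $x_i=T_i^m$, and let $Y\subset\PP^r_k$ be the smooth hypersurface $x_0+\cdots+x_r=0$. Reducing the
equation $F=0$ modulo $p$ gives $Y$ with multiplicity $p^n$. We first replace this by a model with
reduced special fiber.

\subsection{The special fiber}\label{Smodel}

We use Witt vectors of length $n+1$, with Teichm\"uller lifts $[a]$ and ghost components
$\gh_j(a_0,\ldots,a_n)=\sum_{i\le j}p^ia_i^{p^{j-i}}$. Define polynomials $\sigma_j\in\ZZ[T_0,\ldots,T_r]$ by
\[
(\sigma_0,\ldots,\sigma_n)=[x_0]+\cdots+[x_r].
\]
Then $\sigma_j$ is homogeneous of degree $mp^j$, and
\begin{equation}\label{Eghost}
\sigma_0^{p^j}+p\sigma_1^{p^{j-1}}+\cdots+p^j\sigma_j=\sum_{i=0}^rT_i^{mp^j}\qquad(0\le j\le n).
\end{equation}
In particular, $\sigma_0=0$ is the equation of $Y$. Let $\zeta$ be a primitive $p^{n+1}$th root of unity, let
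$R=W(k)[\zeta]$, and let $L$ be the fraction field of $R$.

\begin{proposition}\label{Pmodel}
There is a flat projective $R$-scheme $\cX$ with generic fiber $X_L$ whose special fiber is
\[
Z:\qquad\sigma_0=0,\quad y_0^p=\sigma_1,\quad y_1^p=\sigma_2,\quad\ldots,\quad y_{n-1}^p=\sigma_n .
\]
Here $Z$ lies in the weighted projective space in which $T_i$ has weight $1$ and $y_j$ has weight $mp^j$.
\end{proposition}

\begin{proof}
Let $\varepsilon=[1]+[\zeta]+\cdots+[\zeta^{p-1}]\in W_{n+1}(R)$. Its ghost components are
\[
\gh_j(\varepsilon)=\frac{1-\zeta^{p^{j+1}}}{1-\zeta^{p^j}},
\]
which is nonzero for $j<n$ and zero for $j=n$. Put $y=(y_0,\ldots,y_{n-1},0)$ and
$\varepsilon y=(\tau_0,\ldots,\tau_n)$. The polynomial $\tau_j\in R[y_0,\ldots,y_{n-1}]$ is weighted homogeneous of
degree $mp^j$. Define $\cX$ by the $n+1$ homogeneous equations
\begin{equation}\label{Emodel}
(\sigma_0,\ldots,\sigma_{n-1},\sigma_n+pH)=(\tau_0,\ldots,\tau_n).
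\end{equation}

Over $L$, we may compare ghost components. So (\ref{Emodel}) is equivalent to $F=0$ together with
\[
\gh_j(\varepsilon)\gh_j(y)=\sum_iT_i^{mp^j}\qquad(0\le j<n).
\]
These last equations express the $y_j$ as polynomials in the $T_i$. Hence the generic fiber is $X_L$.
Over $k$, the vector $\varepsilon$ becomes $p$, and $py=(0,y_0^p,\ldots,y_{n-1}^p)$. Hence the special fiber is $Z$.

On both fibers the $T_i$ have no common zero, so $\cX$ is covered by the charts $T_i\ne0$. Each chart of
the ambient space is an affine space of dimension $r+n$ over $R$. In it, $\cX$ is cut out by $n+1$
equations, and its fibers have dimension $r-1$. So $\cX$ is flat over $R$.
\end{proof}

Write $\pi:Z\to Y$ for the projection. It is finite, flat, and a homeomorphism.

\subsection{Differential forms}\label{Sforms}

For $0\le j\le n$, set
\[
\omega_j=\sum_{i=0}^rT_i^{mp^j-1}\,dT_i .
\]
The contraction of $\omega_j$ with the Euler vector field is $\sum x_i^{p^j}=\sigma_0^{p^j}$, which vanishes on
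$Y$. So $\omega_j$ is a section of $\Omega^1_{\PP^r}(mp^j)|_Y$. On a chart $T_s=1$ it is given by the same
formula, with $dT_s=0$. The form $\omega_0$ generates the conormal bundle of $Y$. Differentiating
(\ref{Eghost}) over $\ZZ$ and dividing by $p^j$ gives
\begin{equation}\label{Edsigma}
m\,\omega_j=d\sigma_j+\sum_{a<j}\sigma_a^{p^{j-a}-1}\,d\sigma_a .
\end{equation}

Let $Y^\circ\subset Y$ be the set of points at which $x_0,\ldots,x_r$ span an $\FF_p$-vector space of
dimension at least $n+1$. By Moore's formula (\ref{Emoore}) below, this is the open set on which the
matrix $(x_i^{p^j})_{0\le j\le n,\,0\le i\le r}$ has rank $n+1$. It is nonempty, because at the generic point
of $Y$ the span has dimension $r$. Put $Z^\circ=\pi^{-1}(Y^\circ)$, and let $\cQ$ be the quotient of
$\Omega^1_{Y^\circ}$ by the subsheaf generated by $\omega_1,\ldots,\omega_n$.

\begin{lemma}\label{Lforms}
\begin{enumerate}[(i)]
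\item The sheaf $\cQ$ is locally free of rank $q$, and $\det\cQ\cong\cO_{Y^\circ}(e)$.
\item The scheme $Z$ is integral, $Z^\circ$ is smooth, and pullback of forms identifies $\pi^*\cQ$ with a
subbundle of $\Omega^1_{Z^\circ}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficients of the $\omega_j$ form the matrix
\begin{equation}\label{EA}
A=\bigl(T_i^{mp^j-1}\bigr)_{0\le j\le n,\ 0\le i\le r}.
\end{equation}
Multiplying its $i$th column by $T_i$ gives $(x_i^{p^j})$, so $A$ has rank $n+1$ on $Y^\circ$. On $Y$ these
multiplied columns sum to zero. So on the chart $T_s=1$, the $s$th column of $A$ is a linear
combination of the others. Therefore $\omega_0,\ldots,\omega_n$ are linearly independent at each point of
$Y^\circ$, and $\cQ$ is locally free of rank $r-1-n$. Exterior multiplication by $\omega_1\wedge\cdots\wedge\omega_n$
gives an isomorphism
\begin{equation}\label{Edet}
\det\cQ\;\cong\;\Omega^{r-1}_{Y^\circ}(mp+\cdots+mp^n)\;\cong\;\cO_{Y^\circ}(D-r-1),
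\end{equation}
where we use $\Omega^{r-1}_Y\cong\cO_Y(m-r-1)$. This proves (i).

On a chart, $\Omega^1_Z$ is the quotient of $\pi^*\Omega^1_Y\oplus\bigoplus_j\cO_Z\,dy_j$ by $d\sigma_1,\ldots,d\sigma_n$. By
(\ref{Edsigma}), these generate the same submodule as $\omega_1,\ldots,\omega_n$. So over $Z^\circ$ we have,
locally,
\[
\Omega^1_Z=\pi^*\cQ\oplus\bigoplus_{j=0}^{n-1}\cO_Z\,dy_j ,
\]
which is locally free of rank $r-1=\dim Z$. Thus $Z^\circ$ is smooth. Finally, $Z$ is irreducible and
generically reduced, and it is finite and flat over the smooth variety $Y$, so it is integral.
\end{proof}

By the lemma, a homogeneous polynomial $G$ of degree $e$ defines a form $\eta_G\in H^0(Z^\circ,\Omega^q)$, which is
nonzero if $G$ is nonzero on $Y$. We take $G=T_0^{\,e-\deg G_0}G_0$, with $G_0$ as follows. If $N$ is not a
power of $2$, then $G_0=1$. If $N=2^n$, put
\[
h=\max\bigl(0,\;n-2\lfloor(r-N)/2\rfloor\bigr)
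\]
and
\begin{equation}\label{EG}
G_0=\begin{cases}
\prod_{0\le i<i'\le3}(T_i+T_{i'})&(N,r)=(8,8),\\[2pt]
(T_0+T_1)(T_0+T_2)(T_1+T_2)(T_0+T_1+T_2)&(N,r)=(8,9),\\[2pt]
\bigl(T_0T_1(T_0+T_1)\bigr)^h&\text{otherwise.}
\end{cases}
\end{equation}
We must check that $\deg G_0\le e$. For $N=2^n$ we have $e=2N-2-r$, which equals $6$ and $5$ in the first
two cases. In the third case we may assume $h>0$, which excludes $(N,r)=(4,6)$. If $n\ge4$, then
$3h+(r-N)\le3n+1\le N-2$, as required. If $n=3$, then $r$ is $10$ or $11$, so $3h=3\le e$. No linear factor
of $G$ vanishes on $Y$, so $\eta:=\eta_G$ is nonzero.

\begin{proposition}\label{Pvanish}
The form $\eta$ vanishes at the boundary.
\end{proposition}

\begin{proof}
Let $f:\Spec\cO\to Z$ be as in Definition \ref{Dvanish}. By Lemma \ref{Lorder}, we have
$f^*\eta\in t^\mu\cL^q$ for an explicit $\mu\in\ZZ\cup\{\infty\}$. This $\mu$ is positive by Proposition
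\ref{Pgeneral} if $N$ is not a power of $2$, and by Proposition \ref{Ptwo} if it is.
\end{proof}

\subsection{Finishing the proof}\label{Sfinish}

\begin{theorem}\label{Tmain}
Let $N=mp^n$ with $n\ge1$ and $p\nmid m$, and suppose that
\[
N\le r<m(1+p+\cdots+p^n).
\]
Suppose also that $N\ge5$ or $(N,r)=(4,6)$. Let $F\in\ZZ[T_0,\ldots,T_r]$ be a form of degree $N$ congruent
to $\sum T_i^N$ modulo $p^{n+1}$, and let $X\subset\PP^r_\CC$ be the smooth Fano hypersurface $F=0$. If
$M\Delta_X$ decomposes, then $p\mid M$. In particular, $X$ has no decomposition of the diagonal, and it is
neither stably rational nor retract rational.
\end{theorem}

\begin{proof}
The fields $\overline L$ and $\CC$ are isomorphic, and $F$ has integer coefficients. So we may replace $\CC$ by
$\overline L$. By Proposition \ref{Pmodel}, Lemma \ref{Lforms}(ii), and Lemma \ref{Lspecialize}, the cycle
$M\Delta_Z$ decomposes. Now apply Propositions \ref{Pobstruction} and \ref{Pvanish} to $\eta$.
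\end{proof}

For $2\le r<N$, no positive multiple of the diagonal decomposes, because $X$ has a nonzero form of top
degree (\cite[Lemma 2.2]{To}). We therefore obtain the following.

\begin{corollary}\label{Cexamples}
The following complex Fermat hypersurfaces are not stably rational.
\begin{enumerate}[(i)]
\item The Fermat hypersurface of degree $N\ge5$ in $\PP^N$. Moreover, the degree of any dominant rational
map from $\PP^{N-1}$ to it is divisible by every prime factor of $N$.
\item Those of even degree $N\ge6$ and positive dimension at most $3N/2-2$.
\item Those of degree $N=2^n\ge8$ and positive dimension at most $2N-3$.
\item The Fermat quartic fivefold.
\end{enumerate}
\end{corollary}

\begin{remark}\label{Rexceptions}
The pairs with $r\ge2$ and $N\le r<D$ that (\ref{Erange}) excludes are $(N,r)=(2,2)$, $(3,3)$, $(4,4)$, and
$(4,5)$. The first two give a conic and a cubic surface, which are rational. For the last two, the
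estimates of \S\ref{Scomputations} do not give $\mu>0$, and we do not know whether the diagonal decomposes.
Nor do we know whether $p$ can divide the torsion order of a Fano Fermat hypersurface with $r\ge D$.
\end{remark}

\section{Computations}\label{Scomputations}

It remains to prove the estimates quoted in the proof of Proposition \ref{Pvanish}. Fix
$f:\Spec\cO\to Z$ as in Definition \ref{Dvanish}, and let $v$ be the valuation of $\cO$, with $v(t)=1$.

\subsection{Moore determinants}\label{Smoore}

We represent $\pi\circ f$ by homogeneous coordinates $T_0,\ldots,T_r\in\cO$, not all divisible by $t$, and put
$b_i=v(T_i)$. Apart from $G$, our constructions are symmetric in the coordinates. We call the
coordinates that occur in $G_0$ \emph{marked}, and then relabel so that
\[
0=b_0\le b_1\le\cdots\le b_r .
\]
Let $s$ be the largest index with $b_s=0$, and scale so that $T_s=1$. Since $\sum x_i=0$, we have $s\ge1$.

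For each $i$, choose an element
\[
\ell_i=x_i+\sum_{i'>i}c_{ii'}x_{i'}\qquad(c_{ii'}\in\FF_p)
\]
whose valuation $w_i$ is as large as possible. Then $w_i\ge mb_i$. We may and do take all $c_{0i'}=1$ and
all $c_{si'}=0$, so that $\ell_0=0$ and $\ell_s=1$. The $\ell_i$ have the same $\FF_p$-span as the $x_i$. Let
\[
J=\{1,\ldots,r\}\setminus\{s\},
\]
a set with $q+n$ elements, and let $v_1\le\cdots\le v_{r-1}$ be the numbers $w_i$ ($i\in J$) in increasing order.

\begin{lemma}\label{Ladapted}
\begin{enumerate}[(i)]
\item For $a_i\in\FF_p$, we have $v(\sum a_i\ell_i)=\min\{w_i:a_i\ne0\}$.
\item We have $0<v_n<\infty$.
\item Every $\FF_p$-linear combination of the $x_i$ is congruent to an element of $\FF_p$ modulo $t^{v_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $w$ be the minimum, which we may assume finite. We can discard the terms with $w_i>w$. If
$i$ is the least remaining index, then the sum divided by $a_i$ is one of the elements among which
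$\ell_i$ was chosen. So its valuation is at most $w$, and hence equal to $w$.

By (i), the span of the $x_i$ has dimension $\#\{i:w_i<\infty\}$, and the span of their residues has dimension
$\#\{i:w_i=0\}$. By the hypothesis on $f$, the first number is at least $n+1$ and the second is at most
$n$. As $w_0=\infty$ and $w_s=0$, this gives (ii). Part (iii) holds because the span is generated by $1$ and
the $\ell_i$ with $i\in J$.
\end{proof}

The \emph{Moore determinant} of elements $\lambda_0,\ldots,\lambda_n$ of an $\FF_p$-algebra is
$\Mo(\lambda_0,\ldots,\lambda_n)=\det(\lambda_a^{p^j})_{0\le j,a\le n}$. Moore's formula (\cite[\S1.3]{Go}) states that
\begin{equation}\label{Emoore}
\Mo(\lambda_0,\ldots,\lambda_n)=\pm\prod_{a=0}^n\ \prod_{c_{a+1},\ldots,c_n\in\FF_p}
(\lambda_a+c_{a+1}\lambda_{a+1}+\cdots+c_n\lambda_n).
\end{equation}
Regard the matrix $A$ of (\ref{EA}) as a matrix over $\cO$, and let $\delta$ be the least valuation of its
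maximal minors. It is finite, since the generic point of $\Spec\cO$ maps into $Z^\circ$.

\begin{lemma}\label{Lminor}
Let $I\subset J$ have $n$ elements. Suppose that the numbers $w_i$ $(i\in I)$ are finite, and list them as
$v'_1\le\cdots\le v'_n$. Then
\[
\delta\le\sum_{a=1}^np^{n-a}v'_a-\sum_{i\in I}b_i .
\]
\end{lemma}

\begin{proof}
For each $i$ with $T_i\ne0$, add to the $i$th column of $A$ the multiples $c_{ii'}T_{i'}/T_i$ of the original
columns $i'>i$. These multipliers lie in $\cO$, so we have multiplied $A$ by a unitriangular matrix over
$\cO$, and $\delta$ is unchanged. The new $i$th column is $(\ell_i^{p^j}/T_i)_j$. The minor on the columns
$\{s\}\cup I$ is therefore
\[
\pm\Mo\bigl(1,(\ell_i)_{i\in I}\bigr)\Big/\prod_{i\in I}T_i .
\]
Order the $\ell_i$ by increasing valuation, and apply (\ref{Emoore}) and Lemma \ref{Ladapted}(i).
\end{proof}

When $m=1$, we set
\[
\gamma=\sum_{a=1}^np^{n-a}v_a-\delta .
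\]
Lemma \ref{Lminor} shows that $\gamma\ge0$. For powers of $2$ we need to know more.

\begin{lemma}\label{Lgain}
Suppose that $N=2^n$, so that $n\ge2$.
\begin{enumerate}[(i)]
\item If some coordinate is not a unit, then $\gamma>0$ and $\gamma\ge v_1$.
\item If $r$ is even, then $\gamma\ge v_1$.
\item If $v_1>0$, and two coordinates that are not units have a sum of valuation exactly $v_1$, then
$\gamma\ge2v_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that some coordinate is not a unit. Then $r\in J$, $\ell_r=T_r$, and $w_r=b_r>0$. Let
$I'\subset J\setminus\{r\}$ consist of $n-1$ indices with the smallest values of $w_i$, ties being broken in any
way. We claim that
\begin{equation}\label{Egain}
\gamma\ge\min(w_r,v_n)+\sum_{i\in I'}b_i .
\end{equation}
If $w_r\le v_n$, then the values of $w_i$ on $I=I'\cup\{r\}$ are $v_1,\ldots,v_n$, and (\ref{Egain}) follows from
Lemma \ref{Lminor}. If $w_r>v_n$, then the values on $I'$ are $v_1,\ldots,v_{n-1}$. The column operations in
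the proof of Lemma \ref{Lminor} do not change the last column. By (\ref{Emoore}), the minor on the
columns $\{s\}\cup I'\cup\{r\}$ is
\[
\Mo\bigl(1,(\ell_i)_{i\in I'}\bigr)\prod_{\lambda}(T_r+\lambda)\Big/\prod_{i\in I'}T_i ,
\]
where $\lambda$ runs over the nonzero elements of the $\FF_2$-span of $1$ and the $\ell_i$ ($i\in I'$). This comes
from a polynomial identity in $T_r$, so it is also valid if $T_r=0$. Each $\lambda$ has valuation less than
$w_r$, so the product over $\lambda$ has the same valuation as the Moore determinant in front of it. Hence
\[
\delta\le2\sum_{a=1}^{n-1}2^{n-1-a}v_a-\sum_{i\in I'}b_i ,
\]
which is (\ref{Egain}) in this case. Part (i) follows at once.

For (ii) we may assume $v_1>0$. By Lemma \ref{Ladapted}(iii), each $T_i$ is congruent to $0$ or $1$ modulo
$t$. Since $\sum T_i=0$, the number of units is even. As $r+1$ is odd, (i) applies.

For (iii), note that $b_i\ge v_1$ for all $i>s$, by Lemma \ref{Ladapted}(iii). It suffices to find $i$ with
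$s<i<r$ and $w_i=v_1$, since we can then put $i$ in $I'$ and use (\ref{Egain}). Suppose there is no such
$i$. The coordinates $T_{s+1},\ldots,T_r$ are combinations of $\ell_{s+1},\ldots,\ell_r$, and a sum of two of them
has valuation $v_1$, so $b_r=w_r=v_1$. Then all of $T_{s+1},\ldots,T_r$ have valuation $v_1$, and each of them
involves $\ell_r$. So a sum of two of them does not involve $\ell_r$, and has valuation greater than $v_1$.
This is a contradiction.
\end{proof}

\subsection{Orders of vanishing}\label{Sorders}

For $i\in J$, put $u_i=w_i-(m-1)b_i$ if $w_i<\infty$, and $u_i=\infty$ otherwise. Since $b_i\le w_i/m$, we have
$u_i\ge w_i/m$.

\begin{lemma}\label{Lorder}
There is a subset $B\subset J$ with $q$ elements such that $f^*\eta\in t^\mu\cL^q$, where
\[
\mu=v(G)-\delta+\sum_{i\in B}u_i .
\]
\end{lemma}

\begin{proof}
The pullback of $\Omega^1_{\PP^r}$ to $\Spec\cO$ is free on the symbols $dT_i$ with $i\ne s$, and $dT_s=0$. For
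$i\ne s$, set
\[
\xi_i=dT_i+\sum_{i'>i}c_{ii'}(T_{i'}/T_i)^{m-1}\,dT_{i'}
\]
if $T_i\ne0$, and $\xi_i=dT_i$ if $T_i=0$. These elements form another basis, and $\xi_0=T_0^{1-m}\omega_0$. So the
$\xi_i$ with $i\in J$ form a basis of the pullback $\cM$ of $\Omega^1_Y$. If $T_i\ne0$, then the image of $\xi_i$ in
$\Omega^1_E$ is $d\ell_i/(mT_i^{m-1})$, and if $T_i=0$, then it is zero. In either case,
\begin{equation}\label{Exi}
\text{the image of $\xi_i$ in $\Omega^1_E$ lies in $t^{u_i}\cL^1$.}
\end{equation}

The $s$th column of $A$ is an $\cO$-linear combination of the others. So $\delta$ is the least valuation of a
coefficient of $\omega_0\wedge\cdots\wedge\omega_n$. As $\omega_0$ is a unit multiple of $\xi_0$, it is also the least
valuation of a coefficient of $\omega_1\wedge\cdots\wedge\omega_n\in\bigwedge^n\cM$. Hence there is a subset $B\subset J$
with $q$ elements such that
\[
\omega_1\wedge\cdots\wedge\omega_n\wedge\bigwedge_{i\in B}\xi_i
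\]
is $t^\delta$ times a generator of $\det\cM$. By (\ref{Edet}), the section of $\det\cQ$ defined by $G$ is
represented over $E$ by a unit times $Gt^{-\delta}\bigwedge_{i\in B}\xi_i$. The form $f^*\eta$ is the image of this
element in $\Omega^q_E$, so the lemma follows from (\ref{Exi}).
\end{proof}

When $m=1$, we have $u_i=w_i$, so the sum over $B$ is at least $v_1+\cdots+v_q$. Recalling that $q\ge n$, we get
\begin{equation}\label{Emu}
\mu\ge v(G)+\gamma-\sum_{a=1}^n(p^{n-a}-1)v_a+(v_{n+1}+\cdots+v_q)\qquad(m=1).
\end{equation}

\begin{proposition}\label{Pgeneral}
If $N$ is not a power of $2$, then $\mu>0$.
\end{proposition}

\begin{proof}
Note that $D-N=m(1+p+\cdots+p^{n-1})$.

First suppose $m\ge2$. We may assume that $w_i<\infty$ for all $i\in B$. List these numbers as
$v'_1\le\cdots\le v'_q$, and let $I\subset B$ be a set of $n$ indices giving $v'_1,\ldots,v'_n$. Then $v'_n\ge v_n>0$.
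For $i\in I$ we have
\[
u_i+b_i=w_i-(m-2)b_i\ge2w_i/m ,
\]
and for $i\in B\setminus I$ we have $u_i\ge v'_n/m$. So Lemma \ref{Lminor} gives
\[
m\mu\ge(q-n)v'_n-\sum_{a=1}^n(mp^{n-a}-2)v'_a\ge\bigl(q+n-(D-N)\bigr)v'_n .
\]
Now $q+n=r-1\ge N-1$, while $D-N\le N-m\le N-2$. Hence $\mu>0$.

Next suppose $m=1$, so that $p$ is odd and $p^n\ge5$. By (\ref{Emu}), we have $\mu\ge(q-(D-N))v_n$. Here
\[
q-(D-N)\ge p^n-n-1-\frac{p^n-1}{2}=\frac{p^n-1}{2}-n>0 .\qedhere
\]
\end{proof}

\begin{proposition}\label{Ptwo}
If $N=2^n$, then $\mu>0$.
\end{proposition}

\begin{proof}
By Lemma \ref{Ladapted}(iii), a sum of coordinates that is not a unit has valuation at least $v_1$. If
$v_1>0$, then a sum of two units among the coordinates is not a unit. We use these facts without
further comment.

\smallskip
\emph{Case 1: $(N,r)$ is not $(8,8)$ or $(8,9)$.} Put $j=r-N$. In (\ref{Emu}), use $v_a\le v_n$ for
$2\le a\le n$ and $v_a\ge v_n$ for $a>n$. This gives
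\[
\mu\ge v(G)+\gamma-(N/2-1)v_1+(q-N/2)v_n .
\]
The coefficient $q-N/2=N/2+j-n-1$ is at least $1$ in the present case. Since $v_n\ge v_1$, we obtain
\[
\mu\ge v(G)+\gamma-(n+1-j)v_1+v_n .
\]
For any two coordinates, the product of the two and their sum has valuation at least $v_1$. So
$v(G)\ge hv_1$ by (\ref{EG}). If $j$ is odd, then $h\ge n+1-j$. If $j$ is even, then $h\ge n-j$, and
$\gamma\ge v_1$ by Lemma \ref{Lgain}(ii). Either way, $\mu\ge v_n>0$.

\smallskip
In the two remaining cases, $n=3$, and (\ref{Emu}) reads
\begin{equation}\label{Eeight}
\mu\ge v(G)+\gamma-3v_1-v_2+(v_4+\cdots+v_q).
\end{equation}
If $v_1>0$ and $T,T'$ are two coordinates that are not units, then Lemma \ref{Lgain}(i) and (iii) give
\begin{equation}\label{Epair}
v(T+T')+\gamma>2v_1 .
\end{equation}

\smallskip
\emph{Case 2: $(N,r)=(8,9)$.} Here $q=5$, so (\ref{Eeight}) gives $\mu\ge v(G)+\gamma-3v_1+v_3$. This is positive
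if $v_1=0$. If $v_1>0$, it suffices to show that $v(G)+\gamma>2v_1$. Consider the three marked coordinates.
If all or none of them are units, then $v(G)\ge3v_1$. If exactly two are units, then the sum of these
two and the sum of all three are not units. So $v(G)\ge2v_1$, and $\gamma>0$ by Lemma \ref{Lgain}(i). If
exactly one is a unit, apply (\ref{Epair}) to the other two.

\smallskip
\emph{Case 3: $(N,r)=(8,8)$.} Here $q=4$, and there are four marked coordinates. If $v_2=0$, then
(\ref{Eeight}) gives $\mu\ge v_4\ge v_3>0$. So assume $v_2>0$. It now suffices to show that $v(G)+\gamma>3v_1$.

Suppose $v_1=0$. Then the residues of the coordinates lie in an $\FF_2$-vector space of dimension $2$, which
has three nonzero elements. So either some coordinate is not a unit, and $\gamma>0$, or two marked
coordinates have the same residue, and $v(G)>0$.

Suppose $v_1>0$. If three of the marked coordinates have the same residue, then $v(G)\ge3v_1$, and
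$\gamma\ge v_1>0$ by Lemma \ref{Lgain}(ii). Otherwise exactly two of them are units. Their sum contributes at
least $v_1$ to $v(G)$, and (\ref{Epair}) applies to the other two. In both cases $v(G)+\gamma>3v_1$.
\end{proof}

\end{document}
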